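\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Co}{\mathcal C}
\newcommand{\Ll}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\PV}{P.V.}

\title{Uniform smoothness of the level sets of nonlocal phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

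\begin{abstract}
We consider the fractional Allen--Cahn equation of order $s\in(0,1)$, whose sharp interfaces are nonlocal minimal surfaces. We prove that, where the transition layer is flat, the level sets of a solution satisfy $C^k$ estimates for every $k$, independently of the thickness of the layer. No minimality, stability or energy bound is assumed. In particular, the level sets of minimizers converge smoothly to the regular part of the limit surface.

We also bound the nonlocal mean curvature of the zero set by a power of the thickness. In the periodic case, we show that the rescaled spectrum of the linearized equation converges to that of the nonlocal Jacobi operator.
\end{abstract}
\maketitle

\section{Introduction}

Many variational problems for functions are best understood through their level sets. For the Gagliardo seminorm of $W^{s,1}$ this reduction is exact. By the coarea formula, every level set of a minimizer is a nonlocal minimal surface in the sense of Caffarelli, Roquejoffre and Savin~\cite{CRS}, see~\cite{BDLV0}. The level sets are therefore smooth outside a small set. Bucur, Dipierro, Lombardini and Valdinoci~\cite{BDLV} used the fact that they cannot touch to prove that these $s$-minimal functions are continuous; see~\cite{DFV} for later developments.

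The other basic functional attached to nonlocal minimal surfaces is the sum of the squared $W^{s/2,2}$ seminorm and a double well potential with weight $\eps^{-s}$. It converges to the fractional perimeter as $\eps\to0$, see~\cite{SV12}, and it is the tool by which unstable nonlocal minimal surfaces are constructed~\cite{CFS}. Here the level sets do not decouple. They crowd into a layer of thickness $\eps$, each of them feels the others with a force of order $\eps^{-s}$, and elliptic theory only bounds their curvature by $\eps^{-1}$.
\medskip

This article shows that these level sets are nevertheless as regular as those of an $s$-minimal function, uniformly in $\eps$.

For the classical Allen--Cahn equation, uniform $C^{1,\alpha}$ estimates are due to Caffarelli and C\'ordoba~\cite{CC} and Wang~\cite{W}, see also Savin~\cite{S}. Uniform $C^{2,\alpha}$ estimates are due to Wang and Wei~\cite{WW} and Chodosh and Mantoulidis~\cite{CM}, who used them to control the Morse index. In the nonlocal regime, the layer is known to converge in the Hausdorff sense for minimizers~\cite{SV14}, for critical points of bounded energy~\cite{MSW} and for stable solutions~\cite{CCS}. The closest result to ours is the improvement of flatness of Dipierro, Serra and Valdinoci~\cite{DSV}, on which we rely. It traps the layer, at scale $r$, in a slab of relative width $r^\alpha+(\eps/r)^\alpha$. The second term is of order one at the scale of the layer, and we are not aware of any previous uniform estimate for the oscillation of the normal, or for the curvature, of the level sets.
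\medskip

We now fix the setting. Let $n\ge2$, $s\in(0,1)$, $K(z):=|z|^{-n-s}$ and $f(u):=u-u^3$. We study
\begin{equation}\label{AC}
Lu=\eps^{-s}f(u),\qquad\text{where}\quad Lu(x):=\int_{\R^n}\big(u(x)-u(y)\big)K(x-y)\,dy.
\end{equation}
Solutions are always measurable functions $u\colon\R^n\to(-1,1)$; they are smooth in the open set in which the equation holds. We write $x=(x',x_n)$, we denote by $B'_r$ the balls of $\R^{n-1}$, and we put $\Co E:=\R^n\setminus E$.

\begin{definition}\label{flat}
Given a unit vector $e$, the function $u$ is \emph{$a$-flat in $B_r(z)$ in direction $e$} if, in this ball,
\[
u(y)\le-\tfrac34\ \text{ when }(y-z)\cdot e\le-ar,\qquad u(y)>\tfrac34\ \text{ when }(y-z)\cdot e>ar .
\]
\end{definition}

Our main result says that flatness at one scale controls all derivatives of all nearby level sets.

\begin{theorem}\label{main}
There are $\eta,\varrho,\eps_0>0$, depending only on $n$ and $s$, with the following property. Let $\eps\le\eps_0$, let $u$ solve~\eqref{AC} in $B_1$, and let $u$ be $\eta$-flat in $B_1$ in direction $e_n$. Put $S_0:=B'_{1/2}\times(-\varrho,\varrho)$.

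\emph{(i)} For $|\tau|<3/4$, the set $\{u=\tau\}\cap S_0$ is the graph of a function $v(\cdot,\tau)$ on $B'_{1/2}$. With $\ell(x):=\eps+|x_n-v(x',0)|$ and $C=C(n,s)$,
\[
C^{-1}\eps^s\ell^{-1-s}\le\partial_nu\le|\nabla u|\le C\eps^s\ell^{-1-s}\qquad\text{in }S_0.
\]
In particular, every level set in $S_0$ is locally a graph $x_n=v(x',\tau)$.

\emph{(ii)} For every $k\ge1$ and $\beta\in(0,1)$, the map $x\mapsto(\nabla^k_{x'}v)(x',u(x))$ has norm at most $C(n,s,k,\beta)$ in $C^\beta(S_0)$. In particular, for $|\tau|<3/4$,
\[
\|v(\cdot,\tau)\|_{C^k(B'_{1/2})}\le C(n,s,k),\qquad
\|v(\cdot,\tau)-v(\cdot,0)\|_{C^k(B'_{1/2})}\le C(n,s,k,\beta)\,\eps^\beta .
\]
\end{theorem}

As a consequence, Hausdorff convergence of the layer improves by itself to smooth convergence.

\begin{corollary}\label{conv}
Let $u_\eps$ solve~\eqref{AC} in an open set $\Omega$, and let $u_\eps\to\chi_E-\chi_{\Co E}$ locally uniformly in $\Omega\setminus\partial E$ as $\eps\to0$. Suppose that, near a point of $\Omega\cap\partial E$, the set $E$ is the supergraph of a $C^1$ function $v_E$. Then, near that point and for small $\eps$, the sets $\{u_\eps=\tau\}$ with $|\tau|<3/4$ are graphs, and they converge to the graph of $v_E$ in $C^k$ for every $k$.
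\end{corollary}

If the $u_\eps$ are minimizers and converge to $\chi_E-\chi_{\Co E}$ in $L^1_{\rm loc}(\R^n)$, then $E$ is $s$-minimal and the convergence is locally uniform in $\Omega\setminus\partial E$, by~\cite{SV12,SV14}. The corollary then applies outside a closed set of dimension at most $n-3$, by~\cite{CRS,SV13}. This set is empty if $n=2$, if $n=3$ and $s$ is small~\cite{T}, and if $n\le7$ and $s$ is close to~$1$~\cite{CV}. Singular minimizing cones do exist for $n=8$, and for $n=7$ when $s$ is small~\cite{dPW,P}. We do not settle the open problem of finding the first singular dimension. Our results carry over to~\eqref{AC} any regularity that is known for the limit.

The next result shows that the zero set is a nonlocal minimal surface up to a power of $\eps$. We do not prove that the exponent is optimal.

\begin{theorem}\label{rate}
In the setting of Theorem~\ref{main}, let $\bar u:=\sgn u$ in $B'_{1/2}\times(-\frac12,\frac12)$ and $\bar u:=u$ elsewhere. If $0<\gamma<\min\{s,1-s\}$, then
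\[
\Big|\PV\int_{\R^n}\bar u(y)K(x_0-y)\,dy\Big|\le C(n,s,\gamma)\,\eps^\gamma
\]
for all $x_0=(x',v(x',0))$ with $|x'|<1/4$.
\end{theorem}

Our last result concerns second variations. To avoid boundary effects we state it for $\Z^n$-periodic objects. Let $\T:=[0,1)^n$, $\sigma:=\mathcal H^{n-1}|_{\partial E}$, and let $\nu$ be the inner normal of $E$. For periodic $\phi$ and $g$, put
\begin{align*}
Q_\eps(\phi)&:=\int_\T\phi\,\big(L\phi-\eps^{-s}f'(u_\eps)\phi\big)\,dx,\\
Q_E(g)&:=\frac12\int_{\T}\int_{\R^n}\Big(|g(x)-g(y)|^2-|\nu(x)-\nu(y)|^2g(x)^2\Big)K(x-y)\,d\sigma(y)\,d\sigma(x).
\end{align*}
Up to a constant, $Q_E$ is the second variation of the fractional perimeter~\cite{DdPW}. Let $\lambda_k^\eps$ and $\lambda_k$ be the eigenvalues of these forms in $L^2(\T)$ and $L^2(\T,\sigma)$, in increasing order. We write $\ind$ and $\nul$ for the numbers of negative and of zero eigenvalues. Let $U$ be the increasing solution of $LU=f(U)$ that depends on one variable and satisfies $U(0)=0$ and $U(\pm\infty)=\pm1$. It is unique and $U'>0$, see~\cite{CS}. Put $\kappa:=\int_\R(U')^2$.

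\begin{theorem}\label{spec}
Let $E$ be a periodic open set with nonempty $C^1$ boundary. Let $u_\eps$ be periodic solutions of~\eqref{AC} in $\R^n$ that converge to $\chi_E-\chi_{\Co E}$ locally uniformly in $\R^n\setminus\partial E$. Then $\partial E$ is smooth and
\[
\lim_{\eps\to0}\frac{\lambda_k^\eps}{\eps}=\frac4\kappa\,\lambda_k\qquad\text{for every }k.
\]
Hence, for small $\eps$,
\[
\ind(E)\le\ind(u_\eps)\le\ind(u_\eps)+\nul(u_\eps)\le\ind(E)+\nul(E).
\]
If the kernel of $Q_E$ is spanned by the components of $\nu$, then $u_\eps$ and $E$ have the same index and the same nullity.
\end{theorem}

Lower semicontinuity of the index is known~\cite{CFS}. The last inequality is the nonlocal counterpart of a theorem in~\cite{CM}.
\medskip

The proof of Theorem~\ref{main} constructs no approximate solution. The slopes $\theta_j=\partial_ju/\partial_nu$ solve a symmetric linear equation with weight $\partial_nu$, in which $\eps^{-s}$ no longer appears. This quotient is a standard device for De Giorgi's conjecture~\cite{AC,HRSV}. Our main observation is that the weight is preserved by the flows along the level sets. Differentiating along these flows produces errors which are pointwise unbounded as $\eps\to0$, but which are \emph{antisymmetric} in the two variables of integration. They act as a divergence, and a single H\"older estimate then controls derivatives of every order. We prove that estimate by blow-up, following the method of Simon~\cite{Si}, used for nonlocal equations by Serra~\cite{Se}.

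Section~\ref{s2} contains the quoted results and the gradient bounds. The linear estimate is proved in Section~\ref{s3}, and Theorem~\ref{main} and Corollary~\ref{conv} in Section~\ref{s4}. Sections~\ref{s5} and~\ref{s6} contain the proofs of Theorems~\ref{rate} and~\ref{spec}. A Liouville theorem needed in Section~\ref{s3} is postponed to Appendix~\ref{app}.

\section{Notation and preliminary results}\label{s2}

The constants $c,C>0$ never depend on $u$ or $\eps$. Inside integrals, $K$ stands for $K(x-y)$, and we write $[w]:=w(x)-w(y)$.

We use the interior regularity of $L$, see e.g.~\cite{FR}. If $L\phi=g$ in $B_2$ in the sense of distributions, then
\begin{equation}\label{reg}
\|\phi\|_{C^{s/2}(B_1)}\le C\Big(\|g\|_{L^\infty(B_2)}+\|\phi\|_{L^\infty(B_2)}+\int_{\R^n}\frac{|\phi(y)|\,dy}{(1+|y|)^{n+s}}\Big).
\end{equation}
If $g=F(x,\phi)$ with $F$ smooth, the Schauder estimates bound all derivatives of $\phi$ in $B_1$. In particular, a solution of~\eqref{AC} in $B_1$ with $\eps\le1/32$ satisfies $|\nabla^ju|\le C_j\eps^{-j}$ in $\overline{B_{7/8}}$.

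We also need Theorems~1.1 and~1.2 of~\cite{DSV}. In the second one we use the uniqueness of $U$.

\begin{theorem}[\cite{DSV}]\label{dsv}
There are $\alpha_0,a_0\in(0,1)$ and $p_0>2$, depending on $n$ and $s$, for which the following two statements hold.

\emph{(a)} Let $a<a_0$ and $\eps<a^{p_0}$. Let $u$ solve~\eqref{AC} in the ball of radius $a^{-1/\alpha_0}$ about $0$, with $|u(0)|\le3/4$. Suppose that $u$ is $2^{i\alpha_0}a$-flat in $B_{2^i}$, in some direction, for all integers $i\ge0$ with $2^i\le a^{-1/\alpha_0}$. Then $u$ is $2^{-\alpha_0}a$-flat in $B_{1/2}$ in some direction.

\emph{(b)} Let $Lu=f(u)$ in $\R^n$. Suppose that, for all large $R$, the function $u$ is $a(R)$-flat in $B_R$ in some direction, where $a(R)\downarrow0$. Then $u(x)=U(e\cdot x+b)$ for a unit vector $e$ and some $b\in\R$.
\end{theorem}

We begin with decay estimates away from the layer.

\begin{lemma}\label{decay}
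Let $u$ solve~\eqref{AC} in $B_1$, with $\eps\le1/32$, and let $d$ be the distance from $\{|u|<3/4\}\cup\Co B_{7/8}$. Then, in $B_{7/8}$ and for all $j\ge1$,
\[
1-|u|\le C\eps^s(\eps+d)^{-s},\qquad|\nabla^ju|\le C_j\,\eps^s(\eps+d)^{-s-j}.
\]
\end{lemma}

\begin{proof}
Let $w$ be bounded in $\R^n$ and smooth in $\overline{B_r(x)}$, and let $\eps^sLw+qw=h$ in this ball, with $q\ge1/2$. Then
\begin{equation}\label{loc}
|w(x)|\le C\sup_{B_r(x)}|h|+C(\eps/r)^s\|w\|_{L^\infty(\R^n)}.
\end{equation}
To see this, take a smooth $\psi\ge0$ that vanishes at $x$, equals $\|w\|_{L^\infty}$ outside $B_r(x)$ and satisfies $|L\psi|\le Cr^{-s}\|w\|_{L^\infty}$. Then evaluate the equation at a positive maximum of $\pm w-\psi$.

Fix $x$ with $d:=d(x)>0$. Replacing $u$ by $-u$ if needed, we have $u\ge3/4$ in $B_d(x)$. There $w:=1-u$ solves $\eps^sLw+u(1+u)w=0$, and~\eqref{loc} gives the first bound.

For the second bound we use induction on $j$. Let $M_j$ be the supremum of $\eps^{-s}(\eps+d)^{s+j}|\nabla^ju|$ in $B_{7/8}$, which is finite. Suppose that $d(x)\ge\Lambda\eps$ with $\Lambda\ge1$. Let $\zeta$ be a standard cutoff, equal to $1$ in $B_{d/2}(x)$ and supported in $B_{3d/4}(x)$. In $B_{d/2}(x)$,
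\[
\eps^sL(\zeta w)=-f(u)+\eps^s\int(1-\zeta(y))w(y)K\,dy.
\]
Apply a derivative $\partial^I$ of order $j$. By the inductive hypothesis, $W:=\partial^I(\zeta w)$ satisfies
\[
\eps^sLW-f'(u)W=O(\eps^sd^{-s-j})\ \text{ in }B_{d/4}(x),\qquad\|W\|_{L^\infty}\le C(1+M_j)\eps^sd^{-s-j}.
\]
Since $-f'(u)\ge1/2$ there, \eqref{loc} gives $|\nabla^ju(x)|\le C\eps^sd^{-s-j}(1+\Lambda^{-s}M_j)$. Where $d\le\Lambda\eps$ we use $|\nabla^ju|\le C\eps^{-j}$. Thus $M_j\le C_\Lambda+C\Lambda^{-s}M_j$, and we take $\Lambda$ large.
\end{proof}

From now until the end of Section~\ref{s5}, $u$ is as in Theorem~\ref{main}, and $\eta$ and $\eps_0$ are small.

\begin{lemma}\label{scales}
There are $\alpha,C_0>0$ such that, if $z\in B_{7/8}$, $|u(z)|<3/4$ and $C_0\eps\le r\le1/8$, then $u$ is $C(r^\alpha+(\eps/r)^\alpha)$-flat in $B_r(z)$, in a direction within $1/10$ of $e_n$.

Moreover, along any sequence of such solutions and points with $\eps\to0$, a subsequence of the functions $u(z+\eps x)$ converges in $C^\infty_{\rm loc}$ to $U(e\cdot x+b)$, with $|e-e_n|\le1/10$.
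\end{lemma}

\begin{proof}
Fix a small $a<a_0$, and put
\[
r_0:=\tfrac18a^{1/\alpha_0},\qquad r_j:=2^{-j}r_0,\qquad a_j:=\max\big\{2^{-j\alpha_0}a,\ (2\eps/r_j)^{1/p_0}\big\}.
\]
We have $|z_n|\le\eta$. If $\eta\le ar_0/2$, then $u$ is $a_j$-flat in $B_{r_j}(z)$ in direction $e_n$ for all $j\le0$ with $r_j\le1/8$. Note that $a_{j-i}\le2^{i\alpha_0}a_j$ for $i\ge0$, and that $r_ja_j^{-1/\alpha_0}\le1/8$. Hence Theorem~\ref{dsv}(a), rescaled by $r_j$, shows inductively that $u$ is $a_{j+1}$-flat in $B_{r_{j+1}}(z)$, as long as $a_j<a_0$. Consecutive directions differ by at most $Ca_j$, and
\[
\sum_{0\le j\le J}a_j\le C\big(a+(\eps/r_J)^{1/p_0}\big).
\]
The first claim follows for $a$ small and $C_0$ large.

By interior regularity, a subsequence of the functions $u(z+\eps x)$ converges in $C^\infty_{\rm loc}$ to an entire solution of $Lu=f(u)$. The limit is $CR^{-\alpha}$-flat in $B_R$ for large $R$; the strict inequality in Definition~\ref{flat} survives, after doubling $C$, by Lemma~\ref{decay}. It takes values in $(-1,1)$ by the strong maximum principle. So Theorem~\ref{dsv}(b) applies.
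\end{proof}

We can now prove the gradient bounds. We write $\omega:=\partial_nu$.

\begin{proposition}\label{grad}
The set $\Sigma:=\{u=0\}\cap\big(B'_{3/4}\times(-\frac12,\frac12)\big)$ is the graph of a $1$-Lipschitz function $v_0$, with $|v_0|\le\eta$. Put $\ell(x):=\eps+|x_n-v_0(x')|$. In $P_0:=B'_{2/3}\times(-\frac12,\frac12)$,
\begin{equation}\label{up}
1-|u|\le C\eps^s\ell^{-s},\qquad|\nabla^ju|\le C_j\eps^s\ell^{-s-j}\quad(j\ge1).
\end{equation}
Moreover, there is $\varrho\ge2\eta$ such that
\begin{equation}\label{low}
\omega\ge c\,\eps^s\ell^{-1-s}\qquad\text{in }S:=B'_{5/8}\times(-2\varrho,2\varrho).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{scales} and compactness, for each $\Lambda$ and all sufficiently small $\eps$,
\begin{equation}\label{lay}
\eps\omega\ge c(\Lambda)\quad\text{and}\quad|\nabla_{x'}u|\le\omega\qquad\text{in }B_{\Lambda\eps}(z),
\end{equation}
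whenever $z\in B_{7/8}$ and $|u(z)|<3/4$. Use this with $\Lambda=1$. On each vertical segment $u$ crosses the interval $(-3/4,3/4)$ exactly once, within a length $C\eps$. This gives the claim on $\Sigma$, and~\eqref{up} follows from Lemma~\ref{decay}.

Let now $x\in S$ with $\ell:=\ell(x)\ge\Lambda\eps$ and $\Lambda$ large. Write $u=u_1+u_2$, where $u_1:=\sgn(y_n-v_0(y'))$ in $P_0$ and $u_1:=u$ outside $P_0$. The function $u_1$ is constant near $x$. Integrating by parts in $y_n$,
\[
-\partial_nLu_1(x)=2\int_{B'_{2/3}}K\big(x-(y',v_0(y'))\big)\,dy'+O(1)\ge c\,\ell^{-1-s}-C.
\]
We estimate $u_2$ by~\eqref{up}. In $B_{\ell/8}(x)$ we use the derivative bounds, and outside this ball we use $\int_{B_r(x)}|u_2|\le C\eps^sr^{n-s}$. This gives $|\partial_nLu_2(x)|\le C(\eps/\ell)^s\ell^{-1-s}$. Therefore
\[
-f'(u)\,\omega=-\eps^s\partial_nLu\ge\eps^s\big((c-C\Lambda^{-s})\ell^{-1-s}-C\big)\qquad\text{at }x,
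\]
and $0<-f'(u)\le2$ at $x$. We fix $\Lambda$ large and $\varrho$ small, and then decrease $\eta$ and $\eps_0$. This proves~\eqref{low} where $\ell\ge\Lambda\eps$. In the rest of $S$ it follows from~\eqref{lay}.
\end{proof}

This proves Theorem~\ref{main}(i). Since $\omega>0$ in $S$, its integral on any vertical segment of $S$ is at most~$2$. Together with $\omega\le C/\ell$, this gives
\begin{equation}\label{mass}
\int_{B_r(x)\cap S}\omega\le Cr^{n-1}\min\{1,\,r/\ell(x)\}\qquad\text{for }x\in S,\ r>0.
\end{equation}

\section{A uniform H\"older estimate for the linearized equation}\label{s3}

The following estimate is the core of the paper.

\begin{proposition}\label{lin}
Let $\beta\in(s,1)$, $z_0\in\Sigma$ and $R\ge\eps$, with $B_{2R}(z_0)\subset S$. Let $\chi\in C_c^\infty(B_{2R}(z_0),[0,1])$ be equal to $1$ in $B_R(z_0)$, and put $d\mu:=\chi\omega\,dy$. Let $w$ be smooth in $B_{2R}(z_0)$ and let $G(x,y)=-G(y,x)$. Assume that, for some $A>0$,
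\[
|w|\le AR^\beta\quad\text{and}\quad|G(x,y)|\le A|x-y|^\beta K(x-y)\qquad\text{in }B_{2R}(z_0),
\]
and that
\[
\Big|\int[w]K\,d\mu(y)-\int G(x,y)\,d\mu(y)\Big|\le AR^{\beta-1-s}\qquad\text{for }x\in B_R(z_0).
\]
Then $\osc_{B_r(z_0)}w\le C(n,s,\beta)\,Ar^\beta$ for all $r\in[\eps,R]$.
\end{proposition}

\begin{proof}
\emph{Step 1: blow-up.} Put $d(z):=R-|z-z_0|$ and
\[
M:=\sup\Big\{\Big(\frac{d(z)}{Rr}\Big)^\beta\osc_{B_r(z)}w\ :\ z\in\Sigma\cap B_R(z_0),\ \eps\le r\le\frac{d(z)}2\Big\}<\infty.
\]
The claim is trivial for $r>R/2$, so it suffices to prove $M\le CA$. Suppose that $M/A\to\infty$ along a sequence, indexed by $i$, of data satisfying the assumptions. Choose $z$ and $r$ realizing at least $M/2$, and put $d:=d(z)$ and $m:=M(Rr/d)^\beta$. From $m/2\le\osc w\le2AR^\beta$ we get $r/d\to0$. Hence $r\to0$ and $\eps\to0$.

Rescale by setting
\[
w_i(x):=\frac{w(z+rx)-w(z)}m,\qquad\rho_i(x):=r\,(\chi\omega)(z+rx),\qquad d\mu_i:=\rho_i\,dx,
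\]
and $\eps_i:=\eps/r\le1$, $\ell_i(x):=\ell(z+rx)/r$, $\Sigma_i:=(\Sigma-z)/r$. Then
\begin{equation}\label{norm}
w_i(0)=0,\qquad\osc_{B_1}w_i\ge\tfrac12,\qquad|w_i(x)|\le C(1+|x|)^\beta\ \text{ on }\operatorname{supp}\mu_i .
\end{equation}
The growth bound follows from the definition of $M$ for $|x|\le d/(2r)$, and from $|w|\le AR^\beta$ for larger $|x|$. The definition of $M$ also gives, for $x,y$ in any fixed ball and $i$ large,
\begin{equation}\label{equi}
|w_i(x)-w_i(y)|\le C\big(|x-y|+\ell_i(x)\big)^\beta,
\end{equation}
with $C$ independent of the ball. In $B_{d/r}$ the equation becomes
\begin{equation}\label{eqi}
\int[w_i]K\,d\mu_i(y)=\int G_i(x,y)\,d\mu_i(y)+h_i(x),\qquad|G_i|\le o(1)|x-y|^\beta K,\quad|h_i|\le o(1),
\end{equation}
with $G_i$ antisymmetric. Indeed, the two small factors are at most $A/M$.

The bound~\eqref{mass} is scale invariant. Summing it over dyadic annuli and using $s<\beta<1$, we find
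\begin{equation}\label{ints}
\begin{gathered}
\int|x-y|^\beta K\,d\mu_i(y)\le C\ell_i(x)^{\beta-1-s},\qquad\int|x-y|K\,d\mu_i(y)\le C\ell_i(x)^{-s},\\
\int_{B_\delta(x)}|x-y|^{1+\beta}K\,d\mu_i(y)\le C\delta^{\beta-s},\qquad\int_{\Co B_T(x)}|x-y|^\beta K\,d\mu_i(y)\le CT^{\beta-1-s}.
\end{gathered}
\end{equation}
In particular, the right side of~\eqref{eqi} tends to zero uniformly on sets where $\ell_i$ is bounded below. After passing to a subsequence, one of the following two cases occurs.
\smallskip

\emph{Step 2: the case $\eps_i\to\eps_\infty>0$.} By Lemma~\ref{scales}, $\rho_i$ converges in $C^\infty_{\rm loc}$ to a positive multiple $\rho$ of $U'(e\cdot x/\eps_\infty)$. The functions $\rho_i$ are uniformly bounded, and
\[
L(\rho_iw_i)=w_iL\rho_i+\int[w_i]K\,d\mu_i(y).
\]
By~\eqref{reg} and~\eqref{norm}--\eqref{ints}, a subsequence of the $w_i$ converges locally uniformly to a function $w_\infty$ with $L(\rho w_\infty)=w_\infty L\rho$. By~\eqref{equi}, $\osc_{B_t(p)}w_\infty\le Ct^\beta$ for all $p\in e^\perp$ and $t\ge1$. Lemma~\ref{liou} shows that $w_\infty$ is constant, against~\eqref{norm}.
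\smallskip

\emph{Step 3: the case $\eps_i\to0$.} By Lemma~\ref{scales}, $\Sigma_i$ converges locally uniformly to a hyperplane $\Pi=e^\perp$ with $e\cdot e_n>0$. By~\eqref{up}, $u(z+rx)\to\sgn(e\cdot x)$ and $\rho_i\to0$ locally uniformly off $\Pi$. Hence $\mu_i$ converges weakly to $2(e\cdot e_n)\mathcal H^{n-1}|_\Pi$. By~\eqref{equi}, along a subsequence there is $w_\infty\in C^{\beta}_{\rm loc}(\Pi)$ such that $w_i(x_i)\to w_\infty(x)$ whenever $x_i\to x\in\Pi$.

Multiply~\eqref{eqi} by $\zeta\in C_c^\infty(\R^n)$ and integrate against $\mu_i$. The antisymmetry of $G_i$ gives
\[
\iint[w_i][\zeta]K\,d\mu_i\,d\mu_i=\iint[\zeta]G_i\,d\mu_i\,d\mu_i+2\int\zeta h_i\,d\mu_i .
\]
The right side tends to zero by the second line of~\eqref{ints}. On the left, by~\eqref{equi} and~\eqref{ints}, the region $|x-y|<\delta<1$ contributes at most
\[
C\delta^{\beta-s}+C\int_{B}\ell_i^{\beta-s}\,d\mu_i=C\delta^{\beta-s}+o(1),
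\]
where $B$ is a fixed large ball. The region $|x-y|>T$ contributes at most $CT^{\beta-1-s}$. In the remaining region we can pass to the limit. Therefore
\[
\int_\Pi\int_\Pi[w_\infty][\zeta]K\,d\mathcal H^{n-1}d\mathcal H^{n-1}=0,
\]
that is, $(-\Delta)^{(1+s)/2}w_\infty=0$ in $\Pi\simeq\R^{n-1}$. Such a function is affine~\cite{F}. It grows sublinearly and vanishes at $0$, so $w_\infty\equiv0$.

To contradict~\eqref{norm}, it remains to show that $w_i(x_i)\to0$ when $x_i\to x\notin\Pi$. Let $t:=\dist(x,\Pi)/2$ and $B:=B_t(x)$. Take $\psi\in C_c^\infty(B_{t/2}(x),[0,1])$ equal to $1$ near $x$, and a constant $\Lambda>2\sup_i\sup_B|w_i|$. The maximum of $w_i+\Lambda\psi$ on $\overline B$ is attained at a point $y_i\in B_{t/2}(x)$, and $w_i(y_i)\ge w_i(x_i)$. Since $\rho_i\to0$ uniformly in $B$,
\[
\int_B\big(w_i(y_i)-w_i(y)\big)K(y_i-y)\,d\mu_i\ge-\Lambda\int_B|\psi(y_i)-\psi(y)|K(y_i-y)\,d\mu_i=o(1).
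\]
Evaluating~\eqref{eqi} at $y_i$, we deduce
\[
w_i(y_i)\int_{\Co B}K(y_i-y)\,d\mu_i\le\int_{\Co B}w_i(y)K(y_i-y)\,d\mu_i+o(1).
\]
The right side tends to zero because $w_\infty\equiv0$, and the integral on the left is bounded below. Thus $\limsup w_i(x_i)\le0$. The same argument applies to $-w_i$.
\end{proof}

\section{Tangential derivatives and proofs of Theorem~\ref{main} and Corollary~\ref{conv}}\label{s4}

In $S$ and for $j<n$, we define
\[
\theta_j:=\frac{\partial_ju}{\omega},\qquad D_j:=\partial_j-\theta_j\partial_n .
\]
The map $x\mapsto(x',u(x))$ is a diffeomorphism of $S$ onto its image. In these coordinates $D_j$ is the $j$-th coordinate field, $\omega\,dx$ is the Lebesgue measure, and $\partial_jv=-\theta_j$. So Theorem~\ref{main}(ii) is a bound on $D^I\theta_j$ for all multi-indices $I$. From~\eqref{up} and~\eqref{low} we have the rough bounds
\begin{equation}\label{crude}
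|\nabla^iD^I\theta_j|\le C_{i,I}\,\ell^{-i-|I|}\qquad\text{in }S.
\end{equation}

Let $B_{2R}(z)\subset S$. Let $\chi$ be a standard cutoff, equal to $1$ in $B_{3R/2}(z)$ and compactly supported in $B_{2R}(z)$, and put $d\mu:=\chi\omega\,dy$.

\begin{lemma}\label{diff}
Let $w=D^I\theta_j$ with $|I|=k\ge0$. Suppose that all the functions $D^J\theta_i$ with $|J|<k$ have norm at most $C_1$ in $C^{\beta'}(B_{2R}(z))$, where $\beta'<1$. Then
\[
\int[w]K\,d\mu(y)=\int G(x,y)\,d\mu(y)+h(x)\qquad\text{in }B_R(z),
\]
where $G$ is antisymmetric and, with $C=C(n,s,k,C_1)$,
\[
|G|\le C|x-y|^{(k+1)\beta'-k}K,\qquad|h|\le CR^{-1-s}\big(|w|+R^{-k}\big).
\]
If $k=0$, then $G=0$.
\end{lemma}

\begin{proof}
For $1\le j\le n$, put
\[
T_j(x):=-\int_{\R^n}u(y)\,\partial_{y_j}\big((1-\chi(y))K(x-y)\big)\,dy .
\]
Then $|\nabla^iT_j|\le C_iR^{-1-s-i}$ in $B_R(z)$. Splitting $Lu$ by means of $\chi$ and differentiating, we get
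\[
\partial_jLu(x)=\int[\partial_ju]\,\chi(y)K\,dy+\partial_ju(x)\int(1-\chi(y))K\,dy-T_j(x).
\]
By~\eqref{AC}, $\omega\,\partial_jLu=\partial_ju\;\partial_nLu$. Substituting and dividing by $\omega(x)$, we find
\begin{equation}\label{theta}
\int[\theta_j]K\,d\mu(y)=T_j-\theta_jT_n\qquad\text{in }B_R(z).
\end{equation}
This is the claim for $k=0$.

Write the integral in~\eqref{theta} in the coordinates $(y',u(y))$ and substitute $y'=x'+\xi$. Then $D_i$ acts on it by applying $\mathbf D_i:=D_i^x+D_i^y$ to $[\theta_j]K\chi(y)$, while the measure $\omega\,dy$ is not differentiated. We have
\[
\mathbf D_i[\phi]=[D_i\phi],\qquad\mathbf D_i\,(\partial_n^mK)(x-y)=-[\theta_i]\,(\partial_n^{m+1}K)(x-y).
\]
For fixed $\eps$, all the resulting integrands are $O(|x-y|^{1-n-s})$, which justifies the differentiation. Applying $D^I$ to the left side of~\eqref{theta} gives terms of three kinds.

The first is $\int[w]K\,d\mu$.

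In terms of the second kind, $\chi$ is not differentiated and $K$ is differentiated $m\ge1$ times. Their integrands are multiples of
\[
[D^{J_0}\theta_{i_0}]\cdots[D^{J_m}\theta_{i_m}]\;\partial_n^mK(x-y),\qquad|J_0|+\dots+|J_m|=k-m.
\]
Exchanging $x$ and $y$ multiplies this by $(-1)^{m+1}(-1)^m=-1$. Its size is at most $C|x-y|^{(m+1)\beta'-m}K$, and $m\le k$. These terms form $-G$.

In terms of the third kind, $\chi$ is differentiated. They involve only derivatives of $\theta$ of order less than $k$, and they are supported where $|x-y|\ge R/2$. By~\eqref{mass} they are $O(R^{-1-s-k})$.

Finally, $D^I(T_j-\theta_jT_n)=-wT_n+O(R^{-1-s-k})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We prove by induction on $k\ge0$ that, for every open set $\Omega\Subset S$ and every $\beta\in(0,1)$,
\begin{equation}\label{ind}
\|D^I\theta_j\|_{C^\beta(\Omega)}\le C(n,s,k,\beta,\Omega)\qquad\text{for }|I|=k.
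\end{equation}
Taking $\Omega=S_0$ then gives (ii). The last inequality in (ii) follows because $|v(\cdot,\tau)-v(\cdot,0)|\le C\eps$ for $|\tau|<3/4$.

Assume~\eqref{ind} for all orders less than $k$; this is no assumption when $k=0$. Fix $\beta\in(s,1)$ and $\Omega\Subset\Omega'\Subset S$. Let $d(x):=\dist(x,\Co\Omega')$ and
\[
N:=\max_{|I|=k,\ j<n}\ \sup_{\Omega'}\,d^k|D^I\theta_j|<\infty .
\]
Let $w=D^I\theta_j$ with $|I|=k$. Let $z\in\Sigma\cap\Omega'$ and $R:=d(z)/4$, and suppose that $R\ge\eps$. Choose $\beta'<1$ with $(k+1)\beta'-k\ge\beta$. By Lemma~\ref{diff}, Proposition~\ref{lin} applies with $A=C(N+1)R^{-k-\beta}$. Hence
\begin{equation}\label{oscw}
\osc_{B_r(z)}w\le C(N+1)R^{-k}(r/R)^\beta\qquad\text{for }\eps\le r\le R.
\end{equation}

We claim that $N\le C$. For $k=0$ this is~\eqref{crude}. Let $k\ge1$, $x\in\Omega'$ and $d:=d(x)$, and let $\delta>0$ be small. If $\ell(x)\ge\delta d$, then $|w(x)|\le C(\delta d)^{-k}$ by~\eqref{crude}. Otherwise $\eps<\delta d$, and $x$ lies within $\delta d$ of $z:=(x',v_0(x'))$. Write $w=D_i\tilde w$, where $|\tilde w|\le C$ in $\Omega'$ by induction. Follow the flow of $D_i$ from $x$ for a time $\delta d$. Since $\theta$ is bounded, the trajectory stays in $B_{C\delta d}(z)$. By the mean value theorem it contains a point where $|w|\le C/(\delta d)$. Then~\eqref{oscw} gives
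\[
|w(x)|\le\frac C{\delta d}+C(N+1)\,d^{-k}\delta^\beta .
\]
Altogether $N\le C_\delta+C\delta^\beta N$, and the claim follows for $\delta$ small.

It remains to pass from~\eqref{oscw} to a H\"older bound at all scales. Let $x\in\Omega$ and $\ell:=\ell(x)$. By~\eqref{crude} we may assume that $\ell$ is smaller than a constant depending on $\Omega$. Applying~\eqref{oscw} at $(x',v_0(x'))$ and using that $w$ is bounded in $\Omega$, we get
\[
|w(x)-w(y)|\le C(|x-y|+\ell)^\beta
\]
for $y\in\Omega\cup B_{\ell/4}(x)$. This suffices when $|x-y|\ge\ell/8$. In $B_{\ell/4}(x)$, the oscillation of $w$ is at most $C\ell^\beta$, and $\ell^i|\nabla^iw|\le C_i\ell^{-k}$ by~\eqref{crude}. Interpolation gives
\[
\ell\,|\nabla w|\le C_i\,\ell^{\beta(1-1/i)-k/i}\qquad\text{in }B_{\ell/8}(x).
\]
Taking $i$ large, we obtain~\eqref{ind} with any exponent smaller than $\beta$. Since $\beta$ was arbitrary in $(s,1)$, the induction is complete.
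\end{proof}

\begin{proof}[Proof of Corollary~\ref{conv}]
Choose a small ball $B_r$ about the point, in which $\partial E$ lies within $\eta r/2$ of its tangent plane. For small $\eps$, the function $u_\eps$ is $\eta$-flat in this ball. Theorem~\ref{main}, rescaled by $r$, bounds the level sets in every $C^k$. They converge uniformly to $\partial E$, and hence in every $C^k$.
\end{proof}

\section{Curvature of the zero set and proof of Theorem~\ref{rate}}\label{s5}

We average the equation over the level sets along a vertical line. The forces of order $\eps^{-s}$ between pairs of level sets then cancel.

\begin{proof}[Proof of Theorem~\ref{rate}]
Fix $\beta<1$ with $\beta-s\ge\gamma$. Integrating~\eqref{low} vertically and using~\eqref{up}, we see that in $S_0$ the function $\ell$ is comparable to $b(u)$, where $b(\tau):=\eps(1-|\tau|)^{-1/s}$. Since $\gamma<s$,
\begin{equation}\label{bint}
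\int_{-1}^1b(\tau)^\gamma\,d\tau\le C\eps^\gamma .
\end{equation}

Fix a small $h=h(n,s)\le1/4$ and put $\tau_\pm:=u(x_0\pm he_n)=\pm1+O(\eps^s)$. Since $\theta$ is bounded, for $\tau\in J:=[\tau_-,\tau_+]$ the graph of $v(\cdot,\tau)$ is defined over $B'_h(x')$ and lies in $S_0$. Note that $b\le C$ on $J$. Let $Z:=B'_h(x')\times\R$. On $Z$, let $\tilde u$ be equal to $u$ between the graphs of $v(\cdot,\tau_\pm)$, to $\tau_+$ above them and to $\tau_-$ below them. At $x_\tau:=(x',v(x',\tau))$, equation~\eqref{AC} reads
\begin{equation}\label{split}
\eps^{-s}f(\tau)=\int_Z(\tau-\tilde u(y))K(x_\tau-y)\,dy+c_h\tau+P(x_\tau),
\end{equation}
where $c_h:=\int_{\Co Z}K(x_0-y)\,dy$ and
\[
P(x):=\int_Z(\tilde u-u)(y)K\,dy-\int_{\Co Z}u(y)K\,dy .
\]
We integrate~\eqref{split} over $\tau\in J$. The terms $\eps^{-s}f(\tau)$ and $c_h\tau$ give $O(\eps^s)$.

\emph{The term $P$.} The function $\tilde u-u$ vanishes in a ball of fixed radius about $x_0$. By~\eqref{up}, it also satisfies $|(\tilde u-u)(y)|\le C|y-x_\tau|$. So $P(x_\tau)$ is bounded and $|P(x_\tau)-P(x_0)|\le Cb(\tau)$. Put $u_0(y):=\sgn(y_n-v_0(y'))$ on $Z$. Using~\eqref{up} again, and~\eqref{bint}, we obtain
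\begin{equation}\label{Pterm}
\int_JP(x_\tau)\,d\tau=2\int_Z(u_0-\bar u)K(x_0-y)\,dy-2\int_{\Co Z}\bar u\,K(x_0-y)\,dy+O(\eps^\gamma).
\end{equation}

\emph{The main term.} Let $\mathcal K(\xi,t):=\int_0^tK(\xi,t')\,dt'$, which is even in $\xi$ and odd in $t$. On $Z$,
\[
\tau-\tilde u(y)=\frac12\int_J\Big(\sgn(\tau-\tau')-\sgn\big(y_n-v(y',\tau')\big)\Big)\,d\tau' .
\]
Write $y'=x'+\xi$, restrict first to $|\xi|>\delta$, and integrate in $y_n$ and $\tau$. The first summand cancels by antisymmetry. The second gives $\mathcal K(\xi,v(x'+\xi,\tau')-v(x',\tau))$. Put
\[
a:=v(x',\tau')-v(x',\tau),\qquad p_\tau(\xi):=v(x'+\xi,\tau)-v(x',\tau).
\]
Symmetrize under $(\xi,\tau,\tau')\mapsto(-\xi,\tau',\tau)$ and let $\delta\to0$, which the bounds below allow. The main term becomes
\[
\frac12\int_J\int_J\int_{B'_h}F\,d\xi\,d\tau\,d\tau',\qquad F:=\int_{-p_\tau(-\xi)}^{p_{\tau'}(\xi)}K(\xi,a+t)\,dt .
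\]
Let $F_0(\xi)$ be the value of $F$ for $\tau=\tau'=0$, and put $b:=b(\tau)+b(\tau')$, so that $|a|\le Cb$. By Theorem~\ref{main}(ii),
\[
|p_\tau(\xi)|\le C|\xi|,\quad|p_{\tau'}(\xi)+p_\tau(-\xi)|\le C\big(|a|^\beta|\xi|+|\xi|^2\big),\quad|p_\tau(\xi)-p_0(\xi)|\le Cb^\beta|\xi| .
\]
It follows that
\[
|F|\le C\,\frac{|a|^\beta|\xi|+|\xi|^2}{(|\xi|+|a|)^{n+s}},\qquad|F_0|\le C|\xi|^{2-n-s},\qquad|F-F_0|\le Cb^\beta|\xi|^{1-n-s}.
\]
We use the first two bounds for $|\xi|<b$ and the third for $|\xi|>b$. This gives
\[
\int_{B_h'}|F-F_0|\,d\xi\le Cb^{\beta-s}\le Cb^\gamma .
\]
Moreover, $\int_{B'_h}F_0\,d\xi=-\PV\int_Zu_0K(x_0-y)\,dy$, and $|J|=2+O(\eps^s)$. By~\eqref{bint}, the main term equals
\[
-2\PV\int_Zu_0(y)K(x_0-y)\,dy+O(\eps^\gamma).
\]
Adding~\eqref{Pterm} completes the proof.
\end{proof}

\section{Convergence of the spectrum and proof of Theorem~\ref{spec}}\label{s6}

\begin{proof}[Proof of Theorem~\ref{spec}]
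The boundary of $E$ is smooth by Corollary~\ref{conv}. We write $u=u_\eps$ and
\[
m:=|\nabla u|,\qquad\ell:=\eps+\dist(\cdot,\{u=0\}),\qquad\bar m:=\eps^s\ell^{-1-s},\qquad Y:=\{|u|<\tfrac34\}.
\]
In double integrals, $x$ ranges over $\T$ and $y$ over $\R^n$. Fix $\beta<1$ with $2\beta>1+s$. Cover $\partial E\cap\overline\T$ by finitely many balls in which Theorem~\ref{main} applies after scaling, and use Lemma~\ref{decay}. We find that $Y\subset\{\ell\le C\eps\}$ and $m\le C\bar m$ in $\R^n$. We also find a fixed periodic neighborhood $\mathcal N$ of $\partial E$ in which $m\ge c\bar m$ and $\nu_\eps:=\nabla u/m$ is bounded in $C^\beta$. Moreover, $\nu_\eps(x_\eps)\to\nu(x)$ whenever $x_\eps\to x\in\partial E$, and
\begin{equation}\label{meas}
m\,dx\rightharpoonup2\sigma,\qquad\eps m^2\,dx\rightharpoonup\kappa\sigma .
\end{equation}
The first limit follows from $\nabla u\rightharpoonup2\nu\sigma$. The second follows from Lemma~\ref{scales} along normal lines, by dominated convergence.

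Take the scalar product of $L\nabla u=\eps^{-s}f'(u)\nabla u$ with $\nu_\eps$. In $\mathcal N$ this gives
\[
Lm-\eps^{-s}f'(u)m=-V_\eps,\qquad V_\eps(x):=\int\big(m(y)-\nu_\eps(x)\cdot\nabla u(y)\big)K\,dy .
\]
Hence, for periodic $g$ supported in $\mathcal N$,
\begin{equation}\label{gs}
Q_\eps(gm)=\frac12\iint[g]^2\,m(x)m(y)K\,dx\,dy-\int_\T V_\eps g^2m\,dx .
\end{equation}
For $y\in\mathcal N$, the integrand in $V_\eps$ equals $\frac12|[\nu_\eps]|^2m(y)K\le C|x-y|^{2\beta}m(y)K$. Also, $\int_{B_r(x)}m\le Cr^{n-1}$ for $r\le1$. So $V_\eps$ is locally bounded in $\mathcal N$, uniformly in $\eps$, and
\[
V_\eps(x_\eps)\to\int|[\nu]|^2K\,d\sigma(y)\qquad\text{whenever }x_\eps\to x\in\partial E.
\]
Consequently $Q_\eps(gm)\to4Q_E(g)$ and $\eps\int_\T(gm)^2\to\kappa\int_\T g^2\,d\sigma$ for every fixed smooth $g$. The min-max formula yields $\limsup\lambda_k^\eps/\eps\le4\lambda_k/\kappa$.

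For the opposite inequality, let $\phi_1,\dots,\phi_k$ be the first eigenfunctions of $Q_\eps$, normalized by $\eps\int_\T\phi_i\phi_j=\delta_{ij}$. Let $\phi$ be one of them. Its eigenvalue is at most $C\eps$, and $f'(u)\le-11/16$ outside $Y$. Kato's inequality therefore gives
\[
(\eps^sL+\tfrac12)|\phi|\le3|\phi|\chi_Y .
\]
The kernel of $(\eps^sL+\frac12)^{-1}$ is positive and bounded by $C\eps^sK$. This follows by integrating in time the bound $CtK$ for the fractional heat kernel~\cite{BG}. Thus, for a large fixed $\Lambda$,
\begin{equation}\label{tail}
|\phi(x)|\le C\eps^s\int_Y|\phi(y)|K\,dy\qquad\text{if }\ell(x)\ge\Lambda\eps .
\end{equation}
At such points $\int_YK\,dy\le C\eps\ell^{-1-s}$. The Cauchy--Schwarz inequality then gives $\phi^2/\bar m\le C\eps^{1+s}\int_Y\phi^2K\,dy$. Where $\ell\le\Lambda\eps$ we have $1/\bar m\le C\eps$. We conclude that
\begin{equation}\label{tight}
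\int_\T\frac{\phi^2}{\bar m}\le C,\qquad\int_{\T\cap\{\ell\ge t\}}\frac{\phi^2}{\bar m}\le C\Big(\frac\eps t\Big)^s\quad\text{for }t\ge\Lambda\eps .
\end{equation}
In particular $\int_\T|\phi|\le C$. By~\eqref{tail}, $|\phi|\le C_t\eps^s$ on $\{\ell\ge t\}$ for each fixed $t>0$.

Let $\zeta$ be a smooth periodic cutoff, supported in $\mathcal N$ and equal to $1$ near $\partial E$, and put $g_i:=\zeta\phi_i/m$. The last two bounds show that $\eps\int_\T\zeta^2\phi_i\phi_j\to\delta_{ij}$ and that
\begin{equation}\label{ims}
\begin{split}
Q_\eps(\zeta\phi_i,\zeta\phi_j)&=\frac{\lambda_i^\eps+\lambda_j^\eps}2\int_\T\zeta^2\phi_i\phi_j+\frac12\iint[\zeta]^2\phi_i(x)\phi_j(y)K\,dx\,dy\\
&=\frac{\lambda_i^\eps+\lambda_j^\eps}2\int_\T\zeta^2\phi_i\phi_j+o(1).
\end{split}
\end{equation}
By~\eqref{tight}, $\int_\T g_i^2m\le C$. Comparing~\eqref{gs} and~\eqref{ims}, we get $|\lambda_i^\eps|\le C\eps$ and
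\[
\iint[g_i]^2m(x)m(y)K\,dx\,dy\le C.
\]

For small $r$, divide the $r$-neighborhood of $\partial E$ periodically into cells with $\sigma$-null boundaries, diameter at most $Cr$ and $\sigma$-measure at least $cr^{n-1}$. Let $g_i^r$ be the average of $g_i$ with respect to $m\,dx$ on each cell, and zero outside the cells. The last bound and~\eqref{tight} give
\[
\limsup_{\eps\to0}\int_\T|g_i-g_i^r|^2m\le Cr^{1+s}.
\]
Pass to a subsequence along which the finitely many averages converge for each $r=2^{-q}$, $q$ large. The limiting step functions on $\partial E$ form a Cauchy sequence in $L^2(\T,\sigma)$; call its limit $\bar g_i$.

We may replace $g_i$ by $g_i^r$, let $\eps\to0$ using~\eqref{meas}, and then let $r\to0$. Since $\eps m^2\le Cm$, this gives $\kappa\int_\T\bar g_i\bar g_j\,d\sigma=\delta_{ij}$. In the same way we pass to the limit in the last term of~\eqref{gs}, and in its first term with $K$ replaced by $\min\{K,T\}$. Letting $T\to\infty$ and using~\eqref{ims}, we find, for all $a\in\R^k$,
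\[
4Q_E\Big(\sum_ia_i\bar g_i\Big)\le|a|^2\liminf_{\eps\to0}\frac{\lambda_k^\eps}\eps .
\]
Here the original sequence can be chosen to realize the lower limit. By the min-max formula, $4\lambda_k/\kappa\le\liminf\lambda_k^\eps/\eps$.

The inequalities for the index follow at once. Finally, the functions $\partial_ju$ lie in the kernel of $Q_\eps$. Since $\nabla u\rightharpoonup2\nu\sigma$, for small $\eps$ their span has at least the dimension of the span of the $\nu_j$. This proves the last assertion.
\end{proof}

\appendix
\section{A Liouville theorem for the one-dimensional layer}\label{app}

The following lemma was used, after a dilation, in Step~2 of the proof of Proposition~\ref{lin}. Passing to the limit in~\eqref{up} and~\eqref{low} shows that $U'(t)$ is comparable to $(1+|t|)^{-1-s}$.

\begin{lemma}\label{liou}
Let $\beta\in(0,1)$, let $e$ be a unit vector, and put $\rho(x):=U'(e\cdot x)$. Let $w$ be continuous and satisfy $L(\rho w)=w\,L\rho$ in $\R^n$ in the sense of distributions. If $\osc_{B_r(p)}w\le Cr^\beta$ for all $p\in e^\perp$ and $r\ge1$, then $w$ is constant.
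\end{lemma}

\begin{proof}
Write $t:=e\cdot x$. Since $L\rho=f'(U(t))\rho$, the function $\rho w$ solves a linear equation with smooth coefficient. So $w$ is smooth and
\[
\Ll w(x):=\int[w]\,\rho(y)K\,dy=0.
\]
The operator $\Ll$ commutes with translations along $e^\perp$. By~\eqref{reg}, any family of solutions bounded by $C(1+|x|)^\beta$ is precompact for local uniform convergence, and its limits are solutions.

Let $\beta<\beta'<1$ and $\psi(t):=(1+t^2)^{\beta'/2}$. Then
\[
\Ll\psi(t)=c\int_\R\big(\psi(t)-\psi(t')\big)|t-t'|^{-1-s}U'(t')\,dt'.
\]
For large $|t|$, the region $|t'|\le|t|/2$ contributes at least $c|t|^{\beta'-1-s}$, and the rest is $O(|t|^{\beta'-1-2s})$. So $\Ll\psi>0$ for $|t|>T$, for some $T$.

We claim that any solution $\phi$ with $|\phi|\le C(1+|t|)^\beta$ satisfies
\begin{equation}\label{slab}
\sup_{\R^n}\phi=\sup_{|t|\le T}\phi .
\end{equation}
Indeed, for $\delta>0$ the supremum of $\phi-\delta\psi$ is approached along points with bounded $t$. Translating along $e^\perp$ and passing to the limit, we obtain a solution $\bar\phi$ for which $\bar\phi-\delta\psi$ attains this supremum. At the maximum point $\Ll\psi\le0$, so $|t|\le T$ there. Hence $\phi\le\delta\psi+\sup_{|t|\le T}\phi$, and we let $\delta\to0$.

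For $h\in e^\perp$, we apply~\eqref{slab} to $w(\cdot+h)-w$. Its supremum $M$ is finite and is approached along points $p_k+t_ke$, with $p_k\in e^\perp$ and $|t_k|\le T$. A subsequence of the functions $w(\cdot+p_k)-w(p_k)$ converges to a solution $\bar w$ with $|\bar w|\le C(1+|x|)^\beta$, and $\bar w(\cdot+h)-\bar w$ attains its maximum $M$. Evaluating $\Ll$ at the maximum point shows that $\bar w(\cdot+h)-\bar w\equiv M$. Since $\bar w$ grows sublinearly, $M=0$.

As $h\in e^\perp$ is arbitrary, $w$ depends only on $t$. Then~\eqref{slab} applies to $w$ itself. So $w$ attains its maximum, and it is therefore constant.
\end{proof}

\end{document}
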